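# Non-uniqueness for the two-dimensional Euler equations with exponentially integrable vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yudovich's uniqueness theorem covers vorticities with $\|\omega\|_{L^p}\lesssim\Theta(p)$ and $\int^\infty dp/(p\Theta(p))=\infty$. The best previous unforced counterexamples require $\int^\infty dp/\Theta(p)<\infty$. We prove non-uniqueness on the torus, without force, whenever $\int^\infty dp/(\sqrt p\,\Theta(p))<\infty$. In particular, uniqueness fails for exponentially integrable vorticity. The data are singular cellular steady flows, and within this family our condition is sharp.

## 1. Introduction

We consider the unforced Euler equations on $\mathbb T^2=\mathbb R^2/(2\mathbb Z)^2$:
$$\partial_t\omega+\operatorname{div}(u\omega)=0,\qquad u=(\partial_2\psi,-\partial_1\psi),\qquad -\Delta\psi=\omega .$$
A *weak solution* is a distributional solution with $\omega\in L^\infty_{\rm loc}([0,\infty);L^2)$. Suppose that $\|\omega(0)\|_p\le C\Theta(p)$ for all $p\ge2$, with $\Theta$ nondecreasing. For which $\Theta$ is the solution unique?

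### Previous results

- Yudovich [13] proved uniqueness when $\int^\infty dp/(p\Theta(p))=\infty$, for example when $\Theta(p)=\log p$.
- Vishik [12] proved non-uniqueness for $L^p$ vorticity with an external force.
- Without force, non-uniqueness in the plane was proved in 2026 by Coiculescu [4], Choi [3], and Hou, Qin, Song and Zhang [8]. Choi's data have $\Theta(p)=p^\beta$ for any $\beta>4$.
- The slowest growth I know of is due to Hou, Qin, Song and Zhang [9], who obtain non-uniqueness in the plane whenever $\int^\infty dp/\Theta(p)<\infty$. They prove that this condition is optimal for arrays of disjoint neutral radial vortices, and they leave the general question open.

These results do not decide the case $\Theta(p)=p$, which is the class of exponentially integrable vorticities. We settle this case and go well below it.

### New results

**Theorem 1.** *Let $\Theta:[2,\infty)\to(0,\infty)$ be nondecreasing, with*
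$$\int_2^\infty\frac{dp}{\sqrt p\,\Theta(p)}<\infty .$$
*There is a steady solution $\omega_0$ with $\|\omega_0\|_p\le C\Theta(p)$ for all $p\ge 2$, and a second weak solution $\omega$ with $\omega(0)=\omega_0$ that is not steady on any interval $[0,t]$, $t>0$. The second solution lies in $C([0,\infty);L^p)$ for all $p<\infty$ and is transported by a measure-preserving flow. In particular $\|\omega(t)\|_p=\|\omega_0\|_p$.*

Taking $\Theta(p)=\sqrt p\,\log^2p$ gives one datum with $\exp(|\omega_0|^a)\in L^1$ for every $a<2$. Delaying the second solution gives a continuum of solutions.

To describe the data, call a locally Lipschitz function $\theta:(0,\infty)\to(0,\infty)$ *admissible* if
$$\tfrac14\le s\theta'(s)/\theta(s)\le\tfrac{11}{20}\quad\text{a.e.}$$
Put
$$z(\sigma)=\tfrac12\log(e^2+1/\sigma),\qquad F(\sigma)=\operatorname{sgn}(\sigma)\,\theta(z(|\sigma|)).$$
Let $\psi_0$ be the positive solution of $-\Delta\psi_0=F(\psi_0)$ in $(0,1)^2$ with zero boundary values, extended oddly in each variable. Set $\omega_0=F(\psi_0)$, and let $u_0$ be its velocity. This is a singular version of the Bahouri–Chemin flow [2]. Related steady states were constructed by Elgindi and Huang [6].

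**Theorem 2.** *For admissible $\theta$, the steady state is the only weak solution with datum $\omega_0$ if and only if*
$$\int_1^\infty\frac{ds}{\sqrt s\,\theta(s)}=\infty .$$

We do not reach Yudovich's condition. For general data, the cases $\Theta(p)=p^\beta$ with $0<\beta\le\frac12$ remain open. We treat only the torus.

### Method

Each step of our argument resembles the scheme of He, Huang and Yang [7]. They choose a symmetry class in which a steady flow has a simple dominant unstable mode, with rate $\lambda$, and show that a small disturbance has nonzero projection on that mode. A disturbance of size $\epsilon$, which for them is the viscous forcing, then becomes macroscopic in time $\lambda^{-1}\log(1/\epsilon)$.

We use growth of this kind repeatedly, with a rate that depends on the amplitude. The disturbance at each step is the output of the previous step. As in [3, 8, 9], non-uniqueness follows if the durations are summable.

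The new ingredient is an instability that is much faster than the vorticity. At distance $e^{-s}$ from a saddle of $\psi_0$, the vorticity has size $\theta(s)$ and the strain has size $S(s)\approx s\theta(s)$. The perturbation $\Gamma(t,s)$ of the circulation around that circle approximately satisfies
$$\Gamma_{tt}=(S^2\Gamma_s)_s+\tfrac4\pi S\theta\,\Gamma .$$
At amplitude $e^{-2L}$ this approximation holds for $s<L$, and it gives the rate $\sqrt L\,\theta(L)$. The top mode is separated from the others by a relative gap of order $L^{-1/3}$. Most of the proof consists of showing that the errors are too small to close this gap.

## 2. The steady state

Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\theta$. We use two standard facts.

1. (DiPerna–Lions [5].) For divergence-free $u\in L^\infty_tH^1$, the transport equation has a unique solution in $L^\infty_tL^2$ for each $L^2$ datum. It is given by a measure-preserving flow, and it is continuous in $L^p$ if the datum is in $L^p$, $p<\infty$.
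2. (See [11].) A sequence of weak Euler solutions bounded in $L^\infty_tL^4$ has a subsequence whose velocities converge locally uniformly to that of a weak solution. By mollification, every mean-zero $L^4$ datum therefore has a weak solution that keeps its rotational symmetries.

Define
$$S(s)=\frac2\pi\int_0^s\theta\approx s\theta(s),\qquad \lambda(s)=\Big(\frac4\pi S(s)\theta(s)\Big)^{1/2}\approx\sqrt s\,\theta(s).$$
For $x\in\mathbb T^2$, let $r$ be the distance to $\mathbb Z^2$, and let $d$ be the distance to the grid $\{x_1\in\mathbb Z\}\cup\{x_2\in\mathbb Z\}$. Put $s=\max(1,\log(1/r))$.

For $r\le1/e$ near the origin, we use the coordinate $s$ and the polar angle $\alpha$. Thus $dx=r^2\,ds\,d\alpha$, and $\oint$ denotes integration in $\alpha$. The rotation
$$J(x_1,x_2)=(1-x_2,x_1)$$
permutes the four points of $\mathbb Z^2/(2\mathbb Z)^2$, which we call *saddles*. We use it to carry these coordinates to each saddle.

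**Lemma 3.** *The function $\psi_0$ exists, is $J$-invariant, and defines a steady solution. On $\mathbb T^2$,*
$$\|\omega_0\|_p\lesssim\theta(p),\qquad |\nabla\psi_0|\lesssim Sr,\qquad|\psi_0|\approx Srd. \tag{2.1}$$
*Near the origin, for $r\le 1/e$,*
$$s-C\log(2+s)\le z(|\psi_0|)\le s+C+\log\frac1{|\sin2\alpha|}, \tag{2.2}$$
$$\oint\omega_0\sin2\alpha=4\theta(s)+O\big(s^{-1}\theta(s)\log(2+s)\big), \tag{2.3}$$
$$u_0=S(s)(x_1,-x_2)+O\big(r\theta(s)\log(2+s)\big). \tag{2.4}$$

*Proof.* Let $\psi_*$ be a positive multiple of $x_1(1-x_1)x_2(1-x_2)$ with $-\Delta\psi_*\le\theta(1)$. Consider the continuous functions $g\ge\psi_*$ on $[0,1]^2$ that have all the symmetries of the square. They satisfy $\theta(1)\le F(g)\le F(\psi_*)\in\bigcap_{p<\infty}L^p$. Hence $g\mapsto(-\Delta_{\rm Dir})^{-1}F(g)$ maps this closed convex set continuously into a compact subset of itself, and Schauder's theorem gives $\psi_0$. It is unique because $F$ decreases on $(0,\infty)$.

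The odd extension is $J$-invariant and lies in every $W^{2,p}$, $p<\infty$. It is steady because $\omega_0u_0$ is the rotated gradient of $\int_0^{\psi_0}F$.

The bound $|\psi_0|\gtrsim rd$ gives the upper bound in (2.2), and also $\|z(|\psi_0|)\|_p\lesssim p$. Since $\theta(z)\le\theta(p)(1+z/p)$, we get $\|\omega_0\|_p\lesssim\theta(p)$. Hölder's inequality with $p=4+s$ then gives
$$\|\omega_0\|_{L^4(|x|<r)}\lesssim r^{1/2}\theta(s).$$

We now expand the velocity, as in [10]. Near the origin, $\psi_0$ differs from the Newtonian potential of $\omega_01_{|y|<1/e}$ by a harmonic function that is odd in each variable, so has gradient $O(r)$. Sources in $|y|<2r$ contribute $O(r\theta(s))$ to the velocity. For the other sources use
$$-\log|x-y|=-\log|y|+\sum_{n\ge1}\frac1n\Big(\frac r{|y|}\Big)^n\cos n(\alpha-\alpha_y).$$
The terms $n\ge3$ contribute $O(r\theta(s))$. By oddness, the only other term that survives is the one containing $\sin2\alpha\sin2\alpha_y$. Therefore
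$$u_0=\Sigma(s)(x_1,-x_2)+O(r\theta(s)),\qquad\Sigma(s)=\frac1{2\pi}\int_1^s\oint\omega_0\sin2\alpha .$$
Since $\Sigma\lesssim S$, the upper bounds in (2.1) and the lower bound in (2.2) follow. Next, (2.2) and $\theta'(s)\approx\theta(s)/s$ give (2.3), which gives (2.4). Integrating (2.4) from the nearest axis gives the lower bound in (2.1) for small $r$. Elsewhere it follows from $|\psi_0|\gtrsim rd$. ∎

## 3. A displacement functional

Call a weak solution *labelled* if $\omega=F(\ell)$, where $\ell$ is transported by its flow and $\ell(0)$ is equimeasurable with $\psi_0$. By fact 1, every weak solution with such a datum $F(\ell(0))$ is labelled.

Fix a labelled solution, and put $w=\omega-\omega_0$ and $v=u-u_0$. At each saddle, for $r=e^{-s}\le 1/e$, define
$$\Gamma(s)=\int_{|x|<r}w\,dx,\qquad B(s)=r^2\oint w\cos2\alpha .$$
Hölder's inequality and Stokes' theorem give
$$|\Gamma(s)|\lesssim e^{-2s}\theta(s),\qquad\|\Gamma\|_{L^2(1,\infty)}\lesssim\|v\|_2. \tag{3.1}$$
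Let $\bar v=\Gamma e_\alpha/(2\pi r)$ for $r\le1/e$, and $\bar v=0$ elsewhere. Put $v'=v-\bar v$.

Let $L$ be large. Write $\theta_L,S_L,\lambda_L$ for the values at $L$, and set
$$\epsilon_L=e^{-100L},\qquad z_L(\sigma)=z(|\sigma|+\epsilon_L),\qquad F_L(\sigma)=\operatorname{sgn}(\sigma)\theta(z_L(\sigma)).$$
On the range of $\psi_0$, define the measure $\mu_L=\theta_L\delta_0+n(\sigma)\,d\sigma$, where
$$n(\sigma)=\frac{\rho(z_L(\sigma))}{|\sigma|+\epsilon_L},\qquad \rho(z)=\frac{\theta(z)}z+\frac{\theta_L}{L^{1/10}(L^{2/3}+|z-L|)^{9/10}}.$$
Its mass is $O(\theta_L)$, and $|dF_L|\lesssim\mu_L$. Also $n(\sigma)\approx n(\sigma')$ when $|\sigma|\approx|\sigma'|$. The second term of $\rho$ is needed only in Step 3 of Section 6.

Let $I(t,x)$ be the interval with endpoints $\psi_0(x)$ and $\ell(t,x)$. Define
$$\Omega=\mu_L(I),\qquad W=\int_I|\sigma-\psi_0|\,d\mu_L(\sigma),\qquad N^2=N_L^2=\int_{\mathbb T^2}W+e^{-15L}.$$
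The functional $\int W$ is modelled on the Casimir part of Arnold's functional [1], with $dF$ replaced by a positive measure.

Split $w=w^\flat+w^\sharp$, with $w^\flat=F_L(\ell)-F_L(\psi_0)$. Since $|F-F_L|(\sigma)\lesssim(\epsilon_L/|\sigma|)^{1/5}$ and $|\psi_0|^{-4/5}\in L^1$,
$$|w^\flat|\lesssim\Omega\lesssim\theta_L,\qquad\|w^\sharp\|_4+\|\omega-F_L(\ell)\|_4\lesssim e^{-20L}. \tag{3.2}$$
With $\eta=\min(|\ell-\psi_0|,|\psi_0|)$, we have for every $a>0$
$$W\gtrsim\eta\,\Omega,\qquad \Omega\,1_{\eta\le a}\lesssim\theta_L1_{|\psi_0|\le2a}+a\,n(\psi_0). \tag{3.3}$$
For the first bound, note that the part of $I$ within $\eta/4$ of $\psi_0$ has mass comparable to the part at distance between $\eta/4$ and $\eta/2$. For the second, note that $\eta\le a$ and $|\psi_0|>2a$ force $|I|\le a<|\psi_0|/2$.

Finally, at each saddle put
$$m(s)=r^2\oint(\Omega+|w|)+\theta_L^{-1}\,r\oint|\omega||v'|.$$
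Then $|\Gamma_s|\le m$ and $|B|\le m$.

**Lemma 4.** *At each time,*
$$\int_1^\infty Sm^2\,ds+\|w\|_1^2+\int_{\mathbb T^2}S|v'|^2+\int_{\mathbb T^2}\Omega|v'||\nabla\psi_0|\lesssim\theta_LN^2 .$$

*Proof.* The contribution of $w^\sharp$ to $v'$ is $O(e^{-20L})$ pointwise. Since $N^2\ge e^{-15L}$, all terms containing $w^\sharp$ are harmless. The field $v'$ is bounded, so by (3.2) and Cauchy–Schwarz the last term of $m$ is controlled by $\int S|v'|^2+e^{-15L}$. We may therefore replace $w$ by $w^\flat$, and $m$ by $r^2\oint\Omega$.

*One-dimensional bound.* On a set where $Sr$ is comparable to a constant, (2.1) and (3.3) give a function $g_a$ of one variable with
$$\Omega1_{\eta\le a}\le g_a(d),\qquad\int g_a\lesssim\frac{\theta_La}{Sr}. \tag{3.4}$$
Here $d$ may be replaced by any comparable quantity.

Partition the complement of the saddles into Whitney squares $R$, with side comparable to $r$ and at most $r/100$. On $3R$, the function $d$ is comparable to the distance to one fixed grid line. In the notation below we take this line to be horizontal.

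On a vertical segment in $3R$, or on a circle $r=\text{const}\le1/e$, we have
$$\int\Omega\,dl\lesssim\frac{\theta_La}{Sr}+\frac1a\int W\,dl .$$
Optimizing in $a$ gives
$$\Big(\int\Omega\,dl\Big)^2\lesssim\frac{\theta_L}{Sr}\int W\,dl. \tag{3.5}$$
On circles, this is the bound for $m$. Let $m_j=\int_{j\le s<j+1}\Omega\,dx$. Each such shell meets boundedly many squares, and $\sum_j 1/S(j)<\infty$. So (3.5) on segments gives
$$\|\Omega\|_1^2\lesssim\sum_{j\ge1}S(j)m_j^2\lesssim\theta_LN^2. \tag{3.6}$$

*Distant sources.* Let $K$ be the planar Biot–Savart kernel. For $x\in R$ with $j\le s<j+1$,
$$v'(x)=K*(w^\flat1_{3R})(x)+O\Big(\|\Omega\|_1+r^{-1}\sum_ie^{-|i-j|}m_i\Big).$$
Indeed, the first error covers the regular part of the periodic kernel and the sources near other saddles. For sources $y$ with $|y|\ll r$, subtracting $\bar v$ leaves $K(x-y)-K(x)=O(|y|/r^2)$. The remaining sources outside $3R$ lie at distance $\gtrsim\max(r,|y|)$ from $x$.

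Since $S(j)/S(i)\lesssim(1+|i-j|)^2$, Young's inequality and (3.6) show that these errors satisfy both of the asserted bounds for $v'$.

*Nearby sources.* For $y,y'\in3R$,
$$\int_R\frac{dx}{|x-y||x-y'|}\lesssim1+\log\frac r{|y_1-y_1'|}.$$
Schur's test and (3.5) give
$$\|K*(w^\flat1_{3R})\|_{L^2(R)}^2\lesssim r\int\Big(\int\Omega1_{3R}\,dx_2\Big)^2dx_1\lesssim\frac{\theta_L}S\int_{3R}W .$$
Summing over $R$ proves the bound for $\int S|v'|^2$.

For the last bound, let $E_i=3R\cap\{2^{i-1}<\eta\le2^i\}$ and $W_i=\int_{E_i}W$, for $i\in\mathbb Z$. By (3.3), (3.4) and Hölder's inequality,
$$\int\|\Omega1_{E_i}\|_{L^p(dx_1)}\,dx_2\lesssim\Big(\frac{\theta_L2^i}{Sr}\Big)^{1/p'}(2^{-i}W_i)^{1/p}.$$
For $a\ne0$, the components of $K(\cdot,a)$ are multiples of the Poisson kernel and its conjugate. By M. Riesz's theorem, they act boundedly on $L^{p'}(\mathbb R)$ for $1<p'<\infty$, uniformly in $a$. Hence
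$$\int_{E_i}\Omega\,|K*(w^\flat1_{E_j})|\lesssim\frac{\theta_L}{Sr}\,2^{(i-j)(1/p'-1/p)}\,W_i^{1/p}W_j^{1/p'}.$$
Choose $p=3/2$ if $i\ge j$, and $p=3$ otherwise. The right side is then at most $\theta_L(Sr)^{-1}2^{-|i-j|/3}(W_i+W_j)$. Multiply by $|\nabla\psi_0|\lesssim Sr$ and sum over $i$, $j$ and $R$. ∎

## 4. Evolution equations and uniqueness

We can write
$$W=\int(\psi_0-\sigma)(1_{\psi_0>\sigma}-1_{\ell>\sigma})\,d\mu_L(\sigma).$$
Each $1_{\ell>\sigma}$ is transported, and $u\cdot\nabla\psi_0=v\cdot\nabla\psi_0$. Therefore
$$|\partial_tW+\operatorname{div}(uW)|\le\Omega|v||\nabla\psi_0|. \tag{4.1}$$
The contribution of $\bar v$ to the integral of the right side is $O(\int Sm|\Gamma|\,ds)$. So Lemma 4 gives
$$\int\Omega|v||\nabla\psi_0|\lesssim\theta_LN^2+\theta_L^{1/2}N\sum_{\rm saddles}\|\sqrt S\,\Gamma\|_{L^2(1,\infty)}. \tag{4.2}$$

Next, $\partial_tw+\operatorname{div}(u_0w+v\omega)=0$. The derivative $D=S(x_1\partial_1-x_2\partial_2)$ satisfies
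$$Ds=-S\cos2\alpha,\qquad D\cos2\alpha=2S\sin^22\alpha. \tag{4.3}$$
Since $\bar v$ has no radial component, radial test functions and (2.4) give
$$\Gamma_t=-SB+O(\theta_L\log L\cdot m)\qquad(1\le s\le10L). \tag{4.4}$$

Now test with $\varphi(t,s)\cos2\alpha$, where $\varphi$ is Lipschitz and supported in $2\le s\le L$. We have
$$D(\varphi\cos2\alpha)=-S\varphi_s+S(\varphi_s+2\varphi)\sin^22\alpha,\qquad \bar v\cdot\nabla(\varphi\cos2\alpha)=-\frac{\Gamma\varphi\sin2\alpha}{\pi r^2}.$$
Put $M(s)=r^2\oint|w|\sin^22\alpha$. By (2.3) and (2.4),
$$\frac d{dt}\int B\varphi\,ds=\int\Big(B\varphi_t+S\Gamma_s\varphi_s-\frac4\pi\theta\,\Gamma\varphi\Big)ds+\mathcal E, \tag{4.5}$$
where
$$|\mathcal E|\lesssim\int(\theta_L\log L\cdot m+SM)(|\varphi|+|\varphi_s|)\,ds+\int\Big(\frac{\theta(s)\log L}s+e^{2s}m\Big)|\Gamma\varphi|\,ds .$$

**Proof of uniqueness in Theorem 2.** Let $\omega(0)=\omega_0$ and $\ell(0)=\psi_0$. Put
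$$Y_L^2=N_L^2+\sum_{\rm saddles}\|\Gamma\|_{L^2(1,10L)}^2 .$$
By (3.1), (4.1) and (4.2), $\frac d{dt}N^2\lesssim\lambda_LY_L^2$. By (4.4) and Lemma 4,
$$\|\Gamma_t\|_{L^2(1,10L)}\lesssim(\lambda_L+\theta_L^{3/2}\log L)N\lesssim\lambda_LN.$$
Thus $Y_L'\le C_0\lambda_LY_L$, with $Y_L(0)=e^{-15L/2}$. Also $\|v\|_2\lesssim\theta_L^{1/2}Y_L$.

On the range of $z_L$ we have $\theta_L/L\lesssim\rho\lesssim\theta_L$. Hence $\mu_{L/2}\lesssim L\mu_L$, and
$$Y_{L/2}\lesssim\sqrt L\,Y_L+e^{-15L/4}.$$
Consequently, for large $L$, the bound $Y_L\le e^{-4L}$ on $[0,t]$ implies $Y_{L/2}\le e^{-2L}$ on $[0,t+L/(C_0\lambda_L)]$.

If the integral in Theorem 2 diverges, then $\sum_j2^j/\lambda(2^j)=\infty$. Starting from arbitrarily large dyadic values, we get $Y_L\le e^{-4L}$ at all times, for every large dyadic $L$. Hence $v=0$. ∎

## 5. The dominant mode

From now on, $X\lessapprox Y$ means $X\le C(\log L)^CY$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform in the solution. Unmarked norms are $L^2$ norms in one variable.

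Put
$$c=S/\lambda_L,\qquad V=1-\lambda^2/\lambda_L^2 .$$
On $[1,L]$, admissibility gives
$$0\le V\le1,\qquad V(y)\approx\frac{L-y}L,\qquad \lambda_L^{-1}\lesssim c(y)\lesssim\frac y{\sqrt L},\qquad c'(y)\approx\frac{c(y)}y,$$
and $c(L)\approx\sqrt L$. Consider
$$\mathcal H=-\partial_y\,c^2\partial_y+V$$
on $(1,L)$ with Dirichlet conditions. Let $\kappa_1<\kappa_2<\cdots$ be its eigenvalues, and let $\chi_j$ be orthonormal eigenfunctions, extended by zero, with $\chi_1\geq0$. Put
$$\|\chi\|_*^2=\int(c^2\chi'^2+V\chi^2).$$
Call $\chi$ *low* if it lies in the span of the $\chi_j$ with $\kappa_j\le\log^6L$.

**Lemma 5.** *For large $L$ the following hold.*

*(a) $\kappa_1\approx\kappa_2-\kappa_1\approx L^{-1/3}$. In particular, $\int(V+L^{-1/3})\chi^2\lesssim\|\chi\|_*^2$ for $\chi\in H^1_0$.*

*(b) $\int_{L-2L^{2/3}}^{L-L^{2/3}}\chi_1\approx L^{1/3}$.*

*(c) The function $\chi_1$ changes by $o(1)$ in $L^2$ under each of these operations: changing $L$ by $o(L^{2/3})$; translating by $o(L^{2/3})$; dilating about $L$ by $1+o(1)$; cutting off on an interval of length $o(L^{2/3})$.*

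*(d) For low $\chi$,*
$$c^2|\chi'(y)|\lessapprox L^{1/4}\|\chi\|_*,\qquad c^2|\chi(y)|\lessapprox L^{1/4}(L-y)\|\chi\|_* .$$

*Proof.* Set $y=L-L^{2/3}x$. Then
$$L^{1/3}\mathcal H=-\partial_x(c^2/L)\partial_x+L^{1/3}V.$$
The potential is uniformly Lipschitz in $x$ and comparable to $x$. So every sequence $L\to\infty$ has a subsequence along which the coefficients converge locally uniformly to those of $-a\partial_x^2+U(x)$ on $(0,\infty)$, with $a\approx1$ and $U\approx x$. With a Dirichlet condition at $0$, this operator has positive, simple, discrete spectrum and a strictly positive ground state.

Normalized functions with bounded rescaled quadratic form are locally bounded in $H^1$ and have bounded $\int x\chi^2$. They are therefore precompact in $L^2$. By min–max, the first two rescaled eigenvalues and the rescaled ground state converge along the subsequence. Parameters that differ by $o(L^{2/3})$ have the same limit operator. This proves (a), (b) and (c).

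For (d), put $g=c^2\chi'$. Then $\|g\|\lesssim\sqrt L\|\chi\|_*$ and $\|g'\|=\|V\chi-\mathcal H\chi\|\lessapprox\|\chi\|_*$. The first bound follows from $\|g\|_\infty^2\lesssim\|g\|\|g'\|+\|g\|^2/L$. The second follows by integration, since $c$ increases and $\chi(L)=0$. ∎

## 6. One step of growth

Fix a labelled solution with $J$-invariant $\ell$. The four saddles then have the same $\Gamma$ and $B$, so there is only one dominant mode to follow.

Given a time $t_0$ and a level $L$, put
$$A_L=L^{-10}e^{-2L},\qquad\gamma_1=\sqrt{1-\kappa_1},\qquad T=L^{1/3}\log L .$$
For $\tau=\lambda_L(t-t_0)\in[0,T]$, put
$$A=A_Le^{\gamma_1\tau},\qquad b=L-\tfrac12\gamma_1\tau,\qquad\beta=b/L .$$
Thus $Ae^{2b}=L^{-10}$ and $1-\beta\lessapprox L^{-2/3}$.

Let $\zeta_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\zeta=\zeta_0(s-2)\zeta_0(b-s)$. For $y\in(1,L)$, define
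$$G(\tau,y)=(\zeta\Gamma)(\beta y),\qquad Q(\tau,y)=-(\zeta cB)(\beta y).$$
Say that the solution is *prepared at level $L$ at time $t_0$* if, at $\tau=0$,
$$P:=\tfrac12\langle G+\gamma_1^{-1}Q,\chi_1\rangle\in[\tfrac12A_L,2A_L],\qquad N_L+\|G\|\le A_L\sqrt{\log L}.$$

**Proposition 6.** *Let $L$ be sufficiently large. If the solution is prepared at level $L$ at time $t_0$, then at time $t_0+T/\lambda_L$ it is prepared at some level $L'\in[L-T,L-T/3]$, and $\|v\|_2\gtrsim A_{L'}$.*

*Proof.* We work on the maximal interval $[0,\tau_*]\subset[0,T]$ on which
$$N+\|G\|\le A\log L. \tag{6.1}$$

**Step 1: consequences of Lemma 4.** For $1\le s\le 2L$ we have $(s/L)^2\lesssim S/S_L\lesssim1$. So, with norms over $(1,2L)$,
$$\|cm\|\lesssim N,\qquad\|(s/L)m\|\lessapprox L^{-1/2}A,\qquad\|m\|+\|\Gamma\|_\infty\lessapprox\theta_L^{1/2}A\lesssim L^{11/40}A. \tag{6.2}$$
For $s\ge b+10\log L$ use (3.1). For $b-1\le s\le b+10\log L$, integrate $|\Gamma_s|\le m$ from the right endpoint. This gives
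$$\sup_{s\ge b-1}|\Gamma|\lesssim L^{-1/2}A\log^2L,\qquad\|\sqrt S\,\Gamma\|_{L^2(b-1,\infty)}\lessapprox\theta_L^{1/2}A. \tag{6.3}$$
It follows that $G\in H^1_0(1,L)$ and
$$\|Q\|\lesssim N,\qquad\|G\|_*\lesssim A\log^2L. \tag{6.4}$$

**Step 2: a Morawetz-type estimate.** Near each saddle let
$$k=2-\tilde\zeta\cos2\alpha,\qquad\tilde\zeta=\zeta_0(s-1)\zeta_0(b+1-s),$$
and let $k=2$ elsewhere. By (4.3),
$$(\partial_t+D)k=-2S\tilde\zeta\sin^22\alpha+S\tilde\zeta_s\cos^22\alpha-\tilde\zeta_t\cos2\alpha .$$
On $1\le s\le2$, the last two terms are $O(1)$. On $b\le s\le b+1$, we have $\tilde\zeta_s\le0$ and $|\tilde\zeta_t|\le\lambda_L|\tilde\zeta_s|$. Completing the square there bounds their sum above by $C\lambda_L^2/S_L\lesssim\theta_L$.

For $s\le b+1$, splitting the Biot–Savart integral at distance $r$ gives
$$|v|\lesssim\theta_Lr+\|\Omega\|_1/r+e^{-20L}\lesssim\theta_Lr .$$
Together with (2.4) and $|\nabla k|\lesssim1/r$, this yields
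$$(\partial_t+u\cdot\nabla)k\le-2S\tilde\zeta\sin^22\alpha+C\theta_L\log L .$$

Define
$$\tilde N^2=\int kW+e^{-15L}\approx N^2,\qquad\delta(s)^2=c\,r^2\oint W\sin^22\alpha,\qquad\mathcal D=\|\delta\|_{L^2(2,b)} .$$
Use (4.1), (4.2), Step 1 and $\theta_L/\lambda_L\approx L^{-1/2}$. We obtain
$$\frac d{d\tau}\tilde N^2+\mathcal D^2\le C\tilde N\|G\|+o(A^2)\le\tilde N^2+C\|G\|^2+o(A^2).$$
Since $2\gamma_1>3/2$, integration gives
$$\frac{N(\tau)^2}{A(\tau)^2}\lesssim e^{-\tau/2}\log L+\int_0^\tau e^{-(\tau-\tau')/2}\,\frac{\|G(\tau')\|^2}{A(\tau')^2}\,d\tau'+o(1), \tag{6.5}$$
$$\int_0^{\tau_*}\frac{\mathcal D^2}{A^2}\,d\tau\lessapprox L^{1/3}. \tag{6.6}$$

**Step 3: the term $M$.** In Steps 3 and 4, $\chi$ is low. In integrals over $s$, both $\chi$ and $\chi'$ are evaluated at $y=s/\beta$. We claim that
$$\int_2^bc^2M(|\chi|+|\chi'|)\,ds\lessapprox L^{-7/30}(A+\mathcal D)\|\chi\|_*. \tag{6.7}$$

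Write $M\le M_1+M_2$. Here $M_1$ is the contribution of $w^\flat$ on the set $|\ell-\psi_0|\le|\psi_0|/2$, and $M_2$ contains the rest.

Outside that set, (3.3) gives $|w^\flat|\lesssim W/|\psi_0|$. So by (2.1) and (3.2),
$$\int_2^bM_2\,ds\lesssim e^{2b}N^2+e^{-20L}\lessapprox L^{-10}A .$$
By Lemma 5(d), $M_2$ satisfies (6.7).

On that set, $W\gtrsim n(\psi_0)|\ell-\psi_0|^2$. With $z=z_L(\psi_0)$, the mean value inequality gives
$$|w^\flat|^2\lesssim\frac{(\theta(z)/z)^2}{\rho(z)}\,\frac W{|\psi_0|}.$$
Put $h=L^{-1/3}+(L-s)/L$, so that $h\approx L^{-1/3}+V(y)$. For $s\le L$, the bounds (2.2) also hold for $z_L(\psi_0)$, since $\epsilon_L\le r^2$. Use the first term of $\rho$ when $s\le L/2$, and the second when $s\ge L/2$. In both cases,
$$\frac{(\theta(z)/z)^2}{\rho(z)}\lesssim\frac{\theta(s)}s\,h^{9/10}\Big(1+\log\frac1{|\sin2\alpha|}\Big).$$
Since $|\psi_0|\approx s\theta(s)r^2|\sin2\alpha|$, Cauchy–Schwarz in $\alpha$ gives
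$$M_1^2\lesssim\frac{h^{9/10}\delta^2}{c\,s^2}.$$
Now $c\lesssim s/\sqrt L$ and $h^{9/10}\le L^{1/30}h$. Therefore
$$c^2M_1\lesssim L^{-7/30}h^{1/2}\delta,\qquad cM_1\lesssim L^{-1/4}\delta .$$
By Lemma 5(a), $\|h^{1/2}\chi\|+\|c\chi'\|\lesssim\|\chi\|_*$. This proves (6.7).

**Step 4: the projected equations.** We claim that
$$\frac d{d\tau}\langle G,\chi\rangle=\langle Q,\chi\rangle+E_1(\chi),\qquad\frac d{d\tau}\langle Q,\chi\rangle=\langle G,(1-\mathcal H)\chi\rangle+E_2(\chi), \tag{6.8}$$
where
$$|E_1(\chi)|+|E_2(\chi)|\le L^{-1/5}(A+\mathcal D)\|\chi\|_*. \tag{6.9}$$
We use repeatedly that $\|\chi\|\lesssim L^{1/6}\|\chi\|_*$ and $\|\chi\|_{L^2(1,L/2)}\lesssim\|\chi\|_*$.

By (4.4) and the chain rule,
$$|G_\tau-Q|\lessapprox L^{-1/2}m+1_{[b-1,b]}|\Gamma|+(s/L)(m+|\zeta_s\Gamma|).$$
On $y\le L/2$, the first term has norm $\lessapprox L^{-9/40}A$. Everything else has norm $\lessapprox L^{-1/2}A$. This proves the bound for $E_1$.

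For $E_2$, take $\varphi=-\beta^{-1}\zeta c\,\chi(s/\beta)$ in (4.5), so that $\int B\varphi\,ds=\langle Q,\chi\rangle$. Note that $|\varphi|+|\varphi_s|\lesssim c(|\chi|+|\chi'|)$. After division by $\lambda_L$, the two main terms of (4.5) that contain $\Gamma$ equal
$$-\beta^{-2}\int c(\beta y)^2G_y\chi'\,dy+\int\frac{\lambda(\beta y)^2}{\lambda_L^2}G\chi\,dy+\beta^{-2}\int c^2\zeta_s\Gamma\chi'\,ds-\beta^{-1}\int c\,(\zeta c)_s\Gamma_s\chi\,ds .$$
Setting $\beta=1$ in the coefficients of the first two integrals gives $\langle G,(1-\mathcal H)\chi\rangle$.

The term of $\mathcal E$ containing $M$ is bounded by (6.7). All other errors are listed below. Each stated bound is to be multiplied by $A\|\chi\|_*$ and a power of $\log L$.

1. Replacing $\beta$ by $1$ costs $(1-\beta)(\|G\|_*\|\chi\|_*+\|G\|\|\chi\|)$. By (6.4), this gives $L^{-1/2}$.
2. The cutoff terms are bounded by $\int c^2(|\Gamma\chi'|+m|\chi|)\,ds$ over $[2,3]\cup[b-1,b]$. On $[b-1,b]$, Lemma 5(d), (6.2) and (6.3) give $L^{-1/4}$. On $[2,3]$ we have $c\approx\lambda_L^{-1}$, which gives $L^{-1/2}$.
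3. Since $cc_s\lesssim s/L$, the term $\int cc_sm|\chi|\,ds$ gives $L^{-1/3}$.
4. For $\int B\varphi_\tau\,ds$, use
$$|\varphi_\tau|\lesssim c|\chi|1_{[b-1,b]}+L^{-1}c|\chi|+(s/L)c|\chi'|.$$
The first part is covered by item 2. The others give $L^{-1/2}$.
5. The term $L^{-1/2}\int mc(|\chi|+|\chi'|)\,ds$ gives $L^{-1/3}+L^{-9/40}$, because $L^{-1/2}c\lesssim s/L$.
6. Since $c\,\theta(s)/(s\lambda_L)\lesssim1/L$, the term containing $\theta(s)/s$ gives $L^{-5/6}$.
7. Since $c/\lambda_L\lesssim c^2$, the quadratic term is at most $Ce^{2b}\|m\|\|G\|\|c^2\chi\|_\infty$. By Lemma 5(d), this gives $L^{-8}$.

Every decay exponent exceeds $1/5$, so (6.9) holds for large $L$.

**Step 5: the top mode dominates.** For low $\chi_j$, put $e_j=|E_1(\chi_j)|+|E_2(\chi_j)|$. By duality, (6.9) and (6.6) give
$$\int_0^{\tau_*}\sum_j\frac{e_j^2}{\kappa_jA^2}\,d\tau\lessapprox L^{-2/5+1/3}=L^{-1/15}. \tag{6.10}$$

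Solve (6.8) for $\langle G,\chi_j\rangle$ by Duhamel's formula. The two propagators are
$$\cosh(\tau\sqrt{1-\kappa_j})\quad\text{and}\quad\frac{\sinh(\tau\sqrt{1-\kappa_j})}{\sqrt{1-\kappa_j}}.$$
Both are $O(e^{\gamma_j\tau})$, where $\gamma_j=(1-\min(\kappa_j,\frac12))^{1/2}$. By Lemma 5(a), $\gamma_1-\gamma_j\gtrsim\min(\kappa_j,1)$ for $j\ge2$. Also $\kappa_1T\lesssim\log L$. Hence, for every low mode,
$$\kappa_j\int_0^Te^{-2(\gamma_1-\gamma_j)\tau}\,d\tau\lessapprox1 .$$
By Cauchy–Schwarz and (6.10), the Duhamel terms have $\ell^2$ norm $\lessapprox L^{-1/30}A$. By (6.4), the modes of $G$ that are not low have total norm $O(A/\log L)$. Also $\|G(0)\|+\|Q(0)\|\lesssim A_L\sqrt{\log L}$.

The same Duhamel bound applies to $\langle Q,\chi_1\rangle$. Therefore, for a constant $c_0>0$,
$$\|G-Pe^{\gamma_1\tau}\chi_1\|+|\langle Q,\chi_1\rangle-\gamma_1Pe^{\gamma_1\tau}|\le A\Big(C\sqrt{\log L}\,e^{-c_0L^{-1/3}\tau}+o(1)\Big). \tag{6.11}$$
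With (6.5), this gives $N+\|G\|\lesssim A\sqrt{\log L}$, which strictly improves (6.1). Hence $\tau_*=T$.

For $\tau\ge T/2$, the right side of (6.11) is $o(A)$. Using (6.5) again, we find at $\tau=T$
$$\|G\|\approx A,\qquad N\lesssim A,\qquad\tfrac12\langle G+\gamma_1^{-1}Q,\chi_1\rangle=(1+o(1))Pe^{\gamma_1T}. \tag{6.12}$$

**Step 6: change of level.** Define $L'$ by $A_{L'}=Pe^{\gamma_1T}$. Then $L'=b(T)+O(1)$, which lies in the stated interval, and $A_{L'}\approx A(T)$. The bound $\|v\|_2\gtrsim A_{L'}$ follows from (3.1) and (6.12).

The numbers $z_L(\sigma)$ and $z_{L'}(\sigma)$ differ by $O(1)$ if $|\sigma|\ge\epsilon_{L'}$. Otherwise they are both comparable to $L$ and differ by $O(T)$. Since $T\ll L^{2/3}$ and $\epsilon_{L'}\ge\epsilon_L$, we get $\mu_{L'}\lesssim\mu_L$. Hence $N_{L'}\lesssim A_{L'}$.

By (6.2), (6.3) and (6.12), the functions $\zeta_0(s-2)\Gamma$ and $cB$ have norm $O(A_{L'})$ in $L^2(1,L)$. In particular, the norm condition for preparation at level $L'$ holds.

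The projection in (6.12) pairs $\frac12\zeta_0(s-2)(\Gamma-\gamma_1^{-1}cB)$ with $\beta^{-1}\zeta_0(b-s)\chi_1(s/\beta)$. At level $L'$, the factor $\gamma_1^{-1}c$ is multiplied by $1+o(1)$. By Lemma 5(c), the test function changes by $o(1)$ in $L^2$. So the new projection is $(1+o(1))A_{L'}$, as required. ∎

## 7. Proof of non-uniqueness

### Prepared data

Let $L$ be large, and put $f=L^{-1/3}1_{[L-2L^{2/3},\,L-L^{2/3}]}$. Near each saddle define
$$\ell(0)(s,\alpha)=\psi_0\big(s,\ \alpha-\epsilon e^{2s}f(s)\big),$$
and let $\ell(0)=\psi_0$ elsewhere. Here $\epsilon\approx A_L/\lambda_L$ will be fixed below, so the angles of rotation are $O(L^{-10})$. The function $\ell(0)$ is $J$-invariant and equimeasurable with $\psi_0$.

Rotating circles does not change circulations, so $\Gamma=0$. By oddness $\oint\omega_0\cos2\alpha=0$, and (2.3) gives
$$B=-r^2\sin(2\epsilon e^{2s}f)\oint\omega_0\sin2\alpha=-(8+o(1))\,\theta_L\epsilon f .$$
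Thus $Q=(2\pi+o(1))\lambda_L\epsilon f$. By Lemma 5(b), $P\approx\lambda_L\epsilon$. Choose $\epsilon$ so that $P=A_L$.

By (2.1), $|\ell(0)-\psi_0|\le a(s):=CS_L\epsilon f(s)$. Hence $W\le a\Omega$ and $\eta\le a$. By (3.4),
$$\int W\,dx\lesssim\int\frac{\theta_La^2}{S_L}\,ds\lesssim\lambda_L^2\epsilon^2\lesssim A_L^2 .$$

Let $u^L$ be a $J$-invariant weak solution with initial vorticity $F(\ell(0))$. Its label is $J$-invariant, by uniqueness for the transport equation. We have shown that it is prepared at level $L$ at time $0$. Its datum is obtained by rearranging $\omega_0$ inside shrinking discs, so it converges to $\omega_0$ in every $L^p$, $p<\infty$, as $L\to\infty$.

### End of the proof of Theorem 2

Assume the integral in Theorem 2 converges. Equivalently, $\int_1^\infty ds/\lambda(s)<\infty$.

Fix a large $\Lambda$, and let $L>2\Lambda$. Apply Proposition 6 repeatedly to $u^L$. This gives levels $L=L_0>L_1>\cdots$, one of which, $L_j$, lies in $[\Lambda,2\Lambda]$. Since $\lambda$ increases, that level is reached by time
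$$\sum_{i<j}\frac{3(L_i-L_{i+1})}{\lambda(L_i)}\le t_\Lambda:=3\int_\Lambda^\infty\frac{ds}{\lambda(s)} .$$
Therefore
$$\sup_{0\le t\le t_\Lambda}\|u^L(t)-u_0\|_2\gtrsim A_{2\Lambda}\qquad\text{for all }L>2\Lambda. \tag{7.1}$$

By fact 2, along some sequence $L\to\infty$ the velocities $u^L$ converge locally uniformly to a weak solution $u$ with initial vorticity $\omega_0$. The limit satisfies (7.1) for every large $\Lambda$. Since $t_\Lambda\to0$, it is not steady on any interval $[0,t]$ with $t>0$. ∎

### Proof of Theorem 1

For $j\ge1$, put $a_j=2^{j/2}/\Theta(2^j)$. The hypothesis and monotonicity give $\sum_ja_j<\infty$. Define
$$\theta(s)=\inf_{j\ge1}\ \Theta(2^j)\max\{(2^{-j}s)^{1/4},(2^{-j}s)^{11/20}\}.$$
Then
$$\frac{\sqrt s}{\theta(s)}\le\sum_ja_j\min\{(2^{-j}s)^{1/4},(2^{-j}s)^{-1/20}\}.$$
So $\theta>0$, and integrating against $ds/s$ shows that $\int_1^\infty ds/(\sqrt s\,\theta(s))<\infty$.

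As a function of $\log s$, $\log\theta$ is an infimum of functions with slopes in $[\frac14,\frac{11}{20}]$. Hence $\theta$ is admissible. Choosing $j$ with $2^j\le p<2^{j+1}$ gives $\theta(p)\le2\Theta(p)$.

Lemma 3 now gives $\|\omega_0\|_p\lesssim\Theta(p)$. The solution constructed above is the required second solution. Its continuity and transport properties follow from fact 1. ∎
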